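\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\tp}{\operatorname{top}}

\begin{document}

\title[Involutions and the stable homotopy type of Artin groups]
{Involutions in Coxeter groups and the stable homotopy type of Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\small {\bf Abstract.} Let $G$ be a finite or infinite Coxeter group of
finite rank, and let $\Sigma_G$ be the quotient by $G$ of the complement to
its complexified mirrors. We prove that $\Sigma_G$ is stably homotopy
equivalent to a wedge of Thom spaces over the components of its real locus,
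one for each conjugacy class of involutions. This extends the Brown--Peterson
splitting from the braid groups to the spaces associated with all Artin
groups, and gives a uniform formula for their integral cohomology. For finite
$G$ the summands are smash products of Snaith summands of $\Omega^2S^3$, and
the spheres among them correspond to the special involutions of Felder and
Veselov. We also find the real cohomology ring of $\Sigma_G$ for every $G$.}

\section*{Introduction.}

The study of the cohomology of the braid groups goes back to Arnol'd
\cite{Arnold}, who approached it through the space of monic complex
polynomials of degree $n$ without multiple roots. The groups were computed by
Fuks \cite{Fuks}, F.~Cohen \cite{CLM} and Vainshtein \cite{Vain}. Brown and
Peterson \cite{BP} (see also \cite{CCMM}) gave the answer a geometric form:
after sufficiently many suspensions the space becomes the wedge of the Thom
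spaces
$$T_k=(\M_k)_+\wedge_{S_k}S^k,\qquad 1\le k\le n/2.$$
Here $\M_k$ is the space of $k$ distinct ordered points in the plane, $S_k$
permutes the coordinates of $S^k=\R^k\cup\{\infty\}$, and the subscript $+$
adds a base point. The $T_k$ are the stable summands of $\Omega^2S^3$ found by
Snaith \cite{Snaith}. At the prime $2$ they are suspended Brown--Gitler
spectra.

Every Coxeter group $G$ has a similar space $\Sigma_G=\M_G/G$, where $\M_G$ is
the complement to the complexified mirrors. Its fundamental group is the Artin
group $B_G$ \cite{Brieskorn,Lek}. It is a $K(B_G,1)$ for finite and affine $G$
and in many other cases \cite{Deligne,PS,CD}. A solution of the $K(\pi,1)$
conjecture in general has recently been reported (see \cite{Wegener}). Our
statements concern $\Sigma_G$ itself and do not depend on it.

Salvetti's complex \cite{Salvetti} reduces the cohomology of any given
$\Sigma_G$ to a finite calculation, but closed answers have been obtained one
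family at a time. For the integral groups see \cite{Goryunov,Salvetti} in the
finite case and the recent paper \cite{Weinstein} for the affine types
$\widetilde B,\widetilde C,\widetilde D$. For the ring structure see
\cite{Landi} in the exceptional finite types and \cite{ELM} for even Artin
groups. Felder and Veselov \cite{FV} noticed, by comparing tables, that for
finite $G$ the Betti numbers of $\Sigma_G$ count the conjugacy classes of
certain involutions, which they called {\it special}. They asked for a better
understanding of these involutions and pointed to their role in the
multiplicative structure.

The present paper comes from the remark that the other involutions account
exactly for the torsion, and that this has an explanation valid for all
Coxeter groups.

Complex conjugation acts on $\Sigma_G$. Its fixed set has one component
$\Sigma_\sigma$ for each element $\sigma$ of the set $I_G$ of conjugacy classes
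of involutions, the identity included. The $(-1)$-eigenspace of $\sigma$ in the
reflection representation defines a flat vector bundle $\xi_\sigma$ over
$\Sigma_\sigma$, whose rank we denote by $r(\sigma)$. Our main result is the
stable homotopy equivalence
\begin{equation}\label{main}
(\Sigma_G)_+\ \simeq_s\ \bigvee_{\sigma\in I_G}\Th(\xi_\sigma),
\end{equation}
where $\Th$ denotes the Thom space. It holds for every Coxeter group of finite
rank, and the proof does not use any classification. In particular,
\begin{equation}\label{coh}
H^k(\Sigma_G,\Z)\cong\bigoplus_{\sigma\in I_G}
H^{k-r(\sigma)}(\Sigma_\sigma,\Z_\sigma),
\end{equation}
where $\Z_\sigma$ is the orientation system of $\xi_\sigma$.

For finite $G$ the summands can be written down. The centraliser of $\sigma$
determines a partition $\lambda(\sigma)$ of $r(\sigma)$, and (\ref{main})
becomes
\begin{equation}\label{fin}
(\Sigma_G)_+\ \simeq_s\ \bigvee_{\sigma\in I_G}T_{\lambda(\sigma)},\qquad
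T_\lambda=T_{\lambda_1}\wedge T_{\lambda_2}\wedge\cdots .
\end{equation}
Here $T_\emptyset=T_0=S^0$ and $T_1=S^1$. The summand is a sphere precisely
when $\sigma$ is special. For example, the five classes of involutions of $E_6$
give
$$S^0\vee S^1\vee T_2\vee T_3\vee(S^1\wedge T_3).$$
All the partitions are listed in the Appendix. Formula (\ref{fin}) also holds
for the irreducible affine groups other than $\widetilde A_n$ $(n\ge2)$,
$\widetilde D_{2m+1}$ and $\widetilde E_6$. For $G=S_n$ it is the theorem of
Brown and Peterson, and for finite $G$ the cohomology groups which it predicts
were known case by case. We have not found (\ref{main}) or (\ref{coh}) for a
general $G$ in the literature.

Our second result describes the ring $H^*(\Sigma_G,\R)$ for every $G$. It is
the cohomology of an explicit algebra of differential forms on the fixed
spaces of the involutions, and $r(\sigma)$ defines a second grading on it.

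To prove (\ref{main}) we build a simplicial resolution of the discriminant, in
the manner of Vassiliev \cite{Vass}, from the ordered set of involutions. The
resulting space contains $\Sigma_G$ as an open subset. It also contains a
second open subset, which is a disjoint union indexed by $I_G$. The complements
of both subsets have no cohomology with compact supports. The combinatorial
fact behind this, Proposition \ref{neg}(i), is a relative of the
contractibility theorems of Symonds \cite{Symonds} and Kozlov \cite{Kozlov} for
orbit spaces of ordered sets.

\section*{The quotient space and its real points.}

Let $G$ be a Coxeter group of rank $n$. It acts on the real vector space $V$
dual to the span of the simple roots. Thus the roots are linear functions on
$V$, and we call their kernels {\it mirrors}. Let $U\subset V$ be the interior
of the Tits cone, so that $U=V$ for finite $G$.

We use the following standard facts \cite{Bourbaki,Davis}. The set $U$ is
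convex, $G$ acts on it properly, and the mirrors are locally finite in it. The
stabiliser $G_x$ of a point $x\in U$ is finite and is generated by the
reflections in the mirrors through $x$. The part $\Delta$ of the closed
fundamental chamber lying in $U$ is a convex union of faces and maps
homeomorphically onto $U/G$. A subgroup generated by reflections acts simply
transitively on its own chambers in $U$. In a finite reflection group the
pointwise stabiliser of any set of vectors is generated by reflections.

Put
$$\M_G=\{z=x+iy\in U+iV:\ \alpha(z)\neq0\text{ for all roots }\alpha\},
\qquad \Sigma_G=\M_G/G.$$
The stabiliser $G_z=G_x\cap G_y$ of any $z\in U+iV$ is a finite reflection
group, and it is trivial exactly when $z\in\M_G$.

By an involution we mean any $\sigma\in G$ with $\sigma^2=1$. We write
$V^\pm(\sigma)$ for its eigenspaces, $r(\sigma)=\dim V^-(\sigma)$, and
$C(\sigma)$ for its centraliser. By convexity the set
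$U^\sigma=U\cap V^+(\sigma)$ is non-empty. Hence $\sigma$ is conjugate into one
of the finitely many groups $G_x$, $x\in\Delta$, and $I_G$ is finite. Put
$$F_\sigma=\M_G\cap(U^\sigma+iV^-(\sigma)),\qquad
\Sigma_\sigma=F_\sigma/C(\sigma).$$
Let $\xi_\sigma$ and $\eta_\sigma$ be the vector bundles over $\Sigma_\sigma$
associated with the representations $V^-(\sigma)$ and $V^+(\sigma)$ of
$C(\sigma)$.

\begin{proposition}\label{real}
\begin{enumerate}
\item[(i)] The fixed set of complex conjugation on $\Sigma_G$ is the disjoint
union of the manifolds $\Sigma_\sigma$, $\sigma\in I_G$.
\item[(ii)] The manifold $\Sigma_G$ is parallelisable, and the bundle
$2\eta_\sigma\oplus2\xi_\sigma$ is trivial.
\end{enumerate}
\end{proposition}

{\bf Proof.} The orbit of $z\in\M_G$ is fixed if and only if $\bar z=gz$ for
some $g\in G$. Since the action is free, $g$ is unique and $g^2=1$. The
equation then says that $z\in F_g$. This proves (i).

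By Chevalley's theorem, applied to the groups $G_z$, the quotient $(U+iV)/G$ is
a complex manifold. Shrinking $y$ to zero retracts it onto $U/G\cong\Delta$, so
it is contractible and its tangent bundle is trivial. It contains $\Sigma_G$ as
an open subset. Finally, the restriction of $T\Sigma_G$ to $\Sigma_\sigma$ is
associated with the representation $V\oplus V$ of $C(\sigma)$. \qed

\medskip

For $G=S_n$ the fixed set consists of the real polynomials without multiple
roots. If $\sigma$ is a product of $k$ disjoint transpositions, then
$\Sigma_\sigma$ consists of those with $k$ roots in the upper half-plane. It is
homotopy equivalent to $\M_k/S_k$, and $\Th(\xi_\sigma)\simeq T_k$. So in this
case (\ref{main}) is indeed the Brown--Peterson splitting.

For finite groups the sets $F_\sigma$ are the fixed sets used in \cite{FV}, and
the relation between real components and involutions goes back to Looijenga
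\cite{Loo}.

\section*{Longest involutions in finite reflection groups.}

We order the involutions by setting
$$\tau\le\sigma\quad\text{if}\quad V^+(\tau)\supset V^+(\sigma).$$
Two comparable involutions of $G$ fix a common point of $U$, so they preserve a
common Euclidean structure. Therefore this is a partial order, and
$\tau\le\sigma$ implies that $V^-(\tau)\subset V^-(\sigma)$ and
$\tau\sigma=\sigma\tau$.

In this section $H$ is a finite group generated by reflections of $V$. We fix
an invariant Euclidean structure and regard the roots of $H$ as vectors.

\medskip

{\bf Definition.} An involution $\sigma\in H$ is {\it longest in $H$} if it
fixes no root of $H$, or equivalently if $V^-(\sigma)$ lies in no mirror of
$H$.

\begin{proposition}\label{long}
\begin{enumerate}
\item[(i)] The longest involutions form one conjugacy class of $H$. If $\sigma$
is one of them, its centraliser in $H$ acts simply transitively on the chambers
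which meet $V^-(\sigma)$.
\item[(ii)] Let $\tau\in H$ be an involution, and let $H(\tau)$ be generated by
the reflections in the roots fixed by $\tau$. Then $H(\tau)$ commutes with
every $\tau'\le\tau$. The longest involutions $\sigma\ge\tau$ exist and form
one orbit under conjugation by $H(\tau)$.
\item[(iii)] The longest involutions are exactly the maximal ones.
\end{enumerate}
\end{proposition}

{\bf Proof.} For a chamber $K$ let $w_K\in H$ be the element taking $K$ to
$-K$. These elements are involutions and form one conjugacy class. If $y\in K$,
then $y-w_Ky\in K\cap V^-(w_K)$. Conversely, if $K$ meets $V^-(\sigma)$, then
$\sigma=w_K$. This gives (i), since $H$ is simply transitive on the chambers.

The group $H(\tau)$ is the pointwise stabiliser of $V^-(\tau)$ in $H$. It fixes
$V^-(\tau')$ pointwise for $\tau'\le\tau$, and so commutes with $\tau'$. The
involutions $\sigma\ge\tau$ are the products $\tau u$ with $u$ an involution of
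$H(\tau)$. The roots of $H$ fixed by $\tau u$ are the roots of $H(\tau)$ fixed
by $u$. Hence $\tau u$ is longest in $H$ if and only if $u$ is longest in
$H(\tau)$, and (ii) follows from (i). Part (iii) follows because all longest
involutions have the same value of $r$. \qed

\medskip

The next statement is a form of the folding of root systems
\cite{Steinberg}.

\begin{proposition}\label{fold}
Let $\sigma$ be longest in $H$ and let $\alpha$ be a root of $H$. There is an
element $\rho\in H$, commuting with $\sigma$, which acts on $V^-(\sigma)$ as
the reflection in the hyperplane $\alpha^\perp\cap V^-(\sigma)$, and acts on
$V^+(\sigma)$ either trivially or as a reflection.
\end{proposition}

{\bf Proof.} Let $H'$ be the pointwise stabiliser of this hyperplane. Its roots
are the roots of $H$ whose projections to $V^-(\sigma)$ are multiples of the
projection of $\alpha$. These multiples are non-zero, and the roots giving
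positive multiples form a positive system. The map $-\sigma$ preserves this
system and so permutes its simple roots. The sums over the orbits are linearly
independent, but they lie in $V^-(\sigma)$ and are therefore proportional.
Hence there is only one orbit.

If the orbit is a single root, take for $\rho$ the reflection in it. Otherwise
it is a pair $\beta,\beta'$ with $\beta+\beta'\in V^-(\sigma)$ and
$\beta-\beta'\in V^+(\sigma)$. Take for $\rho$ the longest element of the
dihedral group $H'$ with respect to these simple roots. It is either the
reflection along $\beta+\beta'$, or the rotation by $\pi$ in the plane of
$\beta$ and $\beta'$. \qed

\medskip

Call a locally compact space $A$ {\it negligible} if $H^*_c(A,\Z)=0$. We need
two kinds of negligible spaces.

Consider the simplicial complex whose simplices are the chains of involutions
of $H$, and let $\cO(H)$ be the open star of the vertex $1$. Its points are the
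convex combinations
$$t=t_0\sigma_0+\dots+t_m\sigma_m,\qquad
1=\sigma_0<\sigma_1<\dots<\sigma_m,\quad t_j>0 .$$
We write $\tp(t)=\sigma_m$. The space $\cO(G)$ is defined in the same way.
Groups act on these spaces by conjugation.

\begin{proposition}\label{neg}
\begin{enumerate}
\item[(i)] If $H\ne1$ is normal in a finite group $L\subset GL(V)$, then
$\cO(H)/L$ is negligible.
\item[(ii)] If a finite group $L$ acts linearly on a real vector space $E$ and
some element acts as a reflection, then $E/L$ is negligible.
\end{enumerate}
\end{proposition}

{\bf Proof.} (i) An element preserving a chain fixes all its members. So
$H_c^*(\cO(H)/L,\Z)$ is computed by the dual of the following chain complex.
Its basis consists of the $L$-orbits of chains
$c=(1<\sigma_1<\dots<\sigma_m)$, $m\ge0$, and
$$\partial c=\sum_{j=1}^m(-1)^jc_j,$$
where $c_j$ is $c$ with $\sigma_j$ omitted.

Put $h(c)=0$ if $\sigma_m$ is longest in $H$. Otherwise choose a longest
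involution $w>\sigma_m$ and put $h(c)=(-1)^{m+1}(c<w)$. By Proposition
\ref{long}(ii), any two choices of $w$ are conjugate by an element of $H$
fixing $c$. Thus $h$ is well defined on orbits.

If $\sigma_m$ is not longest, the same $w$ serves for $c$ and for all $c_j$,
and
$$\partial hc=c+(-1)^{m+1}\sum_{j=1}^m(-1)^j(c_j<w)=c-h\partial c .$$
If $\sigma_m$ is longest, then $m\ge1$ because $H\ne1$. In that case $hc=0$ and
$h\partial c=(-1)^mh(c_m)=c$. Hence $\partial h+h\partial$ is the identity.

(ii) We may assume that $L$ acts faithfully and orthogonally. Let $K$ be a
chamber of the subgroup generated by all reflections of $L$, and let $L'$ be
the stabiliser of $K$ in $L$. Then $E/L=\overline K/L'$. Choose $v\in K$ fixed
by $L'$. Since $K\neq E$, the map $(u,s)\mapsto u+sv$ is an $L'$-equivariant
homeomorphism $\partial K\times[0,\infty)\to\overline K$. So $E/L$ is a product
with a closed half-line, and is negligible. \qed

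\section*{Resolution of the discriminant and the splitting.}

We begin with two general remarks. First, if a continuous map $A\to A'$ of
locally compact Hausdorff spaces has negligible fibres, then $A$ is negligible.
This follows from the Leray spectral sequence with compact supports.

Second, each space constructed below is the quotient by $G$ of a locally
compact subset of $U\times V\times\cO(G)$, or of a disjoint union of such
subsets indexed by a class of involutions. In these subsets $\tp(t)$ always
fixes $x$, so locally only a finite part of $\cO(G)$ is involved. The action is
proper because it is proper on $U$. The quotient is unchanged if we keep only
the points with $x\in\Delta$ and identify them by means of the groups $G_x$.
Only finitely many elements of $G$ fix a point of $\Delta$. We thus have a
semialgebraic set with a closed proper semialgebraic equivalence relation, and
the quotient $A$ is semialgebraic \cite{Brumfiel}. In particular, its one-point
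compactification $\widehat A$ is a finite polyhedron.

If $A'\subset A$ is an open semialgebraic subset with negligible complement,
then the collapsing map $\widehat A\to\widehat{A'}$ induces an isomorphism in
integral cohomology. It is therefore a stable homotopy equivalence.

Now define
$$\cX=\{(x,y,t)\in U\times V\times\cO(G):\ \tp(t)\text{ fixes }x\text{ and }y\}/G .$$
If $x+iy\in\M_G$, the only possible $t$ is the vertex $1$. In this way
$\Sigma_G$ is an open subset of $\cX$. For an involution $\sigma$ put
$$U_\sigma=\{x\in U^\sigma:\ \sigma\text{ is longest in }G_x\}.$$
This is the complement in $U^\sigma$ to the mirrors of the roots fixed by
$\sigma$. Put
$$\cX_\sigma=\{(x,y,t):\ x\in U_\sigma,\ y\in V^+(\sigma),\
\tp(t)=\sigma\}/C(\sigma).$$

\begin{proposition}\label{first}
\begin{enumerate}
\item[(i)] The complement of $\Sigma_G$ in $\cX$ is negligible.
\item[(ii)] The spaces $\cX_\sigma$, $\sigma\in I_G$, are disjoint open subsets
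of $\cX$, and the complement of their union is negligible.
\end{enumerate}
\end{proposition}

{\bf Proof.} (i) Forget $t$. The fibre over the orbit of a point $z\notin\M_G$
is $\cO(G_z)/G_z$ with $G_z\ne1$. It is negligible by Proposition \ref{neg}(i).

(ii) Suppose that $\sigma=\tp(t)$ is longest in $G_x$. For a nearby point
$(x',y',t')$ we have $G_{x'}\subset G_x$ and $\tp(t')\ge\sigma$. Since
$\tp(t')\in G_{x'}$ and $\sigma$ is maximal in $G_x$, it follows that
$\tp(t')=\sigma$. Moreover $\sigma$ fixes no root of $G_{x'}$. So, before
passing to the quotient, the sets defining the $\cX_\sigma$ are open. They are
disjoint for distinct involutions, and $G$ permutes them with stabilisers
$C(\sigma)$. This proves the first claim.

At a point of the complement, $\tau=\tp(t)$ fixes a root $\alpha$ of $G_x$.
This time forget $y$. The fibre over the orbit of $(x,t)$ is $V^+(\tau)/L$,
where $L$ is the stabiliser of $(x,t)$. The reflection $s_\alpha$ fixes $x$,
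and it fixes $t$ by Proposition \ref{long}(ii). It acts on $V^+(\tau)$ as a
reflection, because $\tau\alpha=\alpha$. So the fibre is negligible by
Proposition \ref{neg}(ii). \qed

\medskip

This already splits $\widehat\Sigma_G$ stably into pieces indexed by $I_G$. To
identify the pieces we use the same argument once more. Fix $\sigma$, and write
$y=y^++y^-$ with $y^\pm\in V^\pm(\sigma)$. Let $G_1$ be the pointwise
stabiliser of $V^+(\sigma)$. It is a finite reflection group, normal in
$C(\sigma)$, and its involutions are exactly the $\tau\le\sigma$. Put
$$\cY_\sigma=\{(x,y,t):\ x\in U_\sigma,\ y\in V,\ \tp(t)\le\sigma,\
\tp(t)\,y=y\}/C(\sigma).$$
The condition $\tp(t)=\sigma$ defines the open subset $\cX_\sigma$ of
$\cY_\sigma$. The condition $x+iy^-\in\M_G$ defines another open subset
$\cZ_\sigma$. On $\cZ_\sigma$ we have $t=1$, while $y^+$ is arbitrary. Also,
every point $x+iy^-$ of $F_\sigma$ has $x\in U_\sigma$, since a root fixed by
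$\sigma$ vanishes on $y^-$. Thus $\cZ_\sigma$ is the total space of the bundle
$\eta_\sigma$ over $\Sigma_\sigma$.

\begin{proposition}\label{second}
The complements of $\cX_\sigma$ and of $\cZ_\sigma$ in $\cY_\sigma$ are
negligible.
\end{proposition}

{\bf Proof.} On the complement of $\cX_\sigma$ we have $\tau=\tp(t)<\sigma$. So
$\tau$ is not longest in $G_1$ and fixes a root $\alpha$ of $G_1$. The
reflection $s_\alpha$ belongs to $C(\sigma)$, fixes $x$ and $t$, and acts on
$V^+(\tau)$ as a reflection. As before, the map forgetting $y$ has negligible
fibres.

On the complement of $\cZ_\sigma$ forget $y^+$ and $t$. The fibre over the
orbit of $(x,y^-)$ is
$$(V^+(\sigma)\times\cO(H))/L,$$
where $L$ is the stabiliser of $(x,y^-)$ in $C(\sigma)$ and $H=L\cap G_1$. The
group $H$ is the stabiliser of $y^-$ in $G_1$, so it is generated by
reflections. It is normal in $L$ and acts trivially on $V^+(\sigma)$.

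If $H\ne1$, project this fibre further to $V^+(\sigma)/L$. The new fibres are
the spaces $\cO(H)/L_{y^+}$, and they are negligible by Proposition
\ref{neg}(i).

If $H=1$, the fibre is $V^+(\sigma)/L$. Since $x+iy^-\notin\M_G$, some root of
$G_x$ vanishes on $y^-$. Proposition \ref{fold}, applied to $G_x$ and this
root, gives an element $\rho\ne1$ of $L$. It does not lie in $G_1$, because
$H=1$. So it acts on $V^+(\sigma)$ as a reflection, and Proposition
\ref{neg}(ii) applies. \qed

\medskip

We can now prove the main result.

\begin{theorem}\label{T1}
For every Coxeter group $G$ of finite rank there is a stable homotopy
equivalence
$$(\Sigma_G)_+\ \simeq_s\ \bigvee_{\sigma\in I_G}\Th(\xi_\sigma).$$
\end{theorem}

{\bf Proof.} By Propositions \ref{first} and \ref{second} the collapsing maps
$$\widehat\Sigma_G\longleftarrow\widehat\cX\longrightarrow
\bigvee_\sigma\widehat\cX_\sigma\longleftarrow
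\bigvee_\sigma\widehat\cY_\sigma\longrightarrow
\bigvee_\sigma\widehat\cZ_\sigma$$
are stable equivalences.

The manifolds $\Sigma_G$ and $\cZ_\sigma$ have finite semialgebraic atlases,
obtained from the stars of the faces of $\Delta$. Hence they are interiors of
compact manifolds with boundary \cite{Shiota}. For such a manifold $M$,
Atiyah's theorem \cite{Atiyah} says that the Spanier--Whitehead dual of
$\widehat M$ is the Thom spectrum of $-TM$.

By Proposition \ref{real}(ii) the dual of $\widehat\Sigma_G$ is therefore
$S^{-2n}\wedge(\Sigma_G)_+$. The manifold $\cZ_\sigma$ retracts onto
$\Sigma_\sigma$, and its tangent bundle restricts there to
$2\eta_\sigma\oplus\xi_\sigma$. By the same proposition, the negative of this
bundle is stably $\xi_\sigma-2n$. So the dual of $\widehat\cZ_\sigma$ is
$S^{-2n}\wedge\Th(\xi_\sigma)$. It remains to dualise the equivalence and
suspend $2n$ times. \qed

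\medskip

The Thom isomorphism gives the following consequence.

\begin{corollary}
Formula (\ref{coh}) holds for every $G$. The space $\Sigma_G$ and its real
locus have the same total Betti number modulo $2$, so that the Smith inequality
for complex conjugation is an equality.
\end{corollary}

\section*{Centralisers, special involutions and the summands.}

We now describe the spaces $\Sigma_\sigma$. Following \cite{FV}, let $R_1$ and
$R_2$ be the sets of roots with $\sigma\alpha=-\alpha$ and
$\sigma\alpha=\alpha$. The reflections in $R_1$ generate the group $G_1$
introduced above. Let $G_2$ be generated by the reflections in $R_2$. It acts
trivially on $V^-(\sigma)$, and its chambers in $U$ are convex and
$\sigma$-invariant, so they all meet $U^\sigma$.

Choose a chamber $K^-$ of $G_1$ in $V^-(\sigma)$ and a chamber $K^+$ of $G_2$
in $U^\sigma$. Let $\Gamma_\sigma$ be the subgroup of $C(\sigma)$ preserving
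both. Since $G_1\times G_2$ is simply transitive on such pairs of chambers,
$$C(\sigma)=(G_1\times G_2)\rtimes\Gamma_\sigma .$$
The group $G_1$ contains $\sigma$, so its simple roots form a system of
$r(\sigma)$ coordinates on $V^-(\sigma)$. The group $\Gamma_\sigma$ permutes
them. We define $\lambda(\sigma)$ as the partition of $r(\sigma)$ given by the
sizes of the orbits.

\begin{proposition}\label{gamma}
\begin{enumerate}
\item[(i)] A point of $K^++iK^-$ lies in $\M_G$ if and only if its stabiliser
in $\Gamma_\sigma$ is trivial. The quotient of the set of these points by
$\Gamma_\sigma$ is $\Sigma_\sigma$, and it is connected.
\item[(ii)] Let $\Gamma_\sigma$ be finite and $\lambda=\lambda(\sigma)$. Then
$$\Gamma_\sigma=\prod_jS_{\lambda_j},\qquad
\Sigma_\sigma\simeq\prod_j\M_{\lambda_j}/S_{\lambda_j},\qquad
\Th(\xi_\sigma)\simeq T_\lambda .$$
\end{enumerate}
\end{proposition}

For finite $G$ the structure of the groups $\Gamma_\sigma$ was determined by
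Serre \cite{Serre}.

\medskip

{\bf Proof.} (i) Note that $K^+\subset U_\sigma$. If a root vanishes at
$x+iy\in K^++iK^-$, Proposition \ref{fold} for $G_x$ gives an element
$\rho\ne1$ of $C(\sigma)$ fixing this point. Then $\rho\in\Gamma_\sigma$. The
converse holds because $G$ acts freely on $\M_G$.

For $x+iy\in F_\sigma$ no root of $R_2$ vanishes at $x$ and no root of $R_1$
vanishes at $y$. So each $(G_1\times G_2)$-orbit in $F_\sigma$ meets $K^++iK^-$
exactly once. The remaining roots remove from this convex set a locally finite
family of subspaces of codimension $2$, which leaves it connected.

(ii) The finite group $\Gamma_\sigma$ fixes a point $x_0+iy_0$ of $K^++iK^-$.
It is then the stabiliser of $K^-$ in the centraliser of $\sigma$ in $G_{x_0}$.
The mirrors of $G_{x_0}$ cut $K^-$ into pieces, and by Proposition
\ref{long}(i) the group $\Gamma_\sigma$ permutes the pieces simply
transitively. In particular it acts faithfully on $V^-(\sigma)$. It also acts
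faithfully on $V^+(\sigma)$, because $\Gamma_\sigma\cap G_1=1$.

Two adjacent pieces are exchanged by one of the elements $\rho$ of Proposition
\ref{fold}. These elements therefore lie in $\Gamma_\sigma$ and generate it,
and they act as reflections on both eigenspaces. A permutation of coordinates
which is a reflection is a transposition. Hence
$\Gamma_\sigma=\prod S_{\lambda_j}$.

All transpositions of this group act on $V^+(\sigma)$ as reflections, being
conjugate to the generators. Choose unit normals for the adjacent
transpositions. Since the action is faithful and the Coxeter graph is a union
of paths, their signs can be chosen so that the Gram matrix is the standard
one. So, up to trivial summands, $V^+(\sigma)+iV^-(\sigma)$ is the permutation
representation $\mathbb C^{r(\sigma)}$. Rescaling along the rays from
$x_0+iy_0$ identifies the open convex set $K^++iK^-$ equivariantly with this
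whole space. The claims about $\Sigma_\sigma$ and $\xi_\sigma$ now follow from
(i). \qed

\begin{corollary}\label{C2}
Formula (\ref{fin}) holds if $G$ is finite, and also if $G$ is an irreducible
affine group whose finite Weyl group contains $-1$.
\end{corollary}

{\bf Proof.} We only have to see that $\Gamma_\sigma$ is finite in the affine
case. The set $U^\sigma$ is the cone over an affine space. If $\bar\sigma$ is
the linear part of $\sigma$, then $-\bar\sigma$ is an involution of the finite
Weyl group, so the fixed space of $\bar\sigma$ is spanned by roots. All affine
roots with these linear parts belong to $R_2$. Hence $K^+$ is the cone over a
bounded polytope, and its stabiliser is finite. \qed

\medskip

The homology of the $T_k$ is known \cite{CLM}. For $k\ge2$ the reduced integral
homology is finite, with no elements of order $p^2$ for any prime $p$. The
reduced Poincar\'e polynomials $P_k(t)$ modulo $p$ are given by
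$$\sum_{k\ge0}P_k(t)u^k=\prod_{j\ge0}\bigl(1+t^{2p^j-1}u^{p^j}\bigr)
\prod_{j\ge1}\bigl(1-t^{2p^j-2}u^{p^j}\bigr)^{-1}.$$
So for the groups of Corollary \ref{C2} the Poincar\'e polynomial of $\Sigma_G$
modulo $p$ is
$$\sum_{\sigma\in I_G}\prod_jP_{\lambda_j(\sigma)}(t).$$
The torsion of $H_*(\Sigma_G,\Z)$ has square-free exponent, and the free part
has one generator of degree $r(\sigma)$ for each class with $\Gamma_\sigma=1$.
These data determine the integral homology.

In \cite{FV} an involution of a finite group $G$ is called special if every
root either restricts on $V^-(\sigma)$ to a non-zero multiple of a root of
$R_1$, or restricts on $V^+(\sigma)$ to a non-zero multiple of a root of $R_2$.

\begin{proposition}\label{special}
For finite $G$ the following are equivalent: $\sigma$ is special;
$C(\sigma)=G_1\times G_2$; $\Sigma_\sigma$ is contractible;
$\Th(\xi_\sigma)$ is homotopy equivalent to a sphere.
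\end{proposition}

{\bf Proof.} A root violates the condition exactly when it vanishes both at
some $x\in V^+(\sigma)$ outside the mirrors of $G_2$ and at some
$y\in V^-(\sigma)$ outside the mirrors of $G_1$. Hence $\sigma$ is special if
and only if $K^++iK^-\subset\M_G$. The finite group $\Gamma_\sigma$ has a fixed
point in this convex set, so by Proposition \ref{gamma}(i) the inclusion holds
if and only if $\Gamma_\sigma=1$. The rest follows from Proposition
\ref{gamma}(ii), since $T_k$ is rationally trivial for $k\ge2$. \qed

\medskip

{\bf Remark.} The space $\M_k/S_k$ has Euler characteristic $0$ for $k\ge2$. So
the Euler characteristic of $F_\sigma$ is $|C(\sigma)|$ for special $\sigma$,
and is $0$ otherwise. By the Lefschetz formula this number is the trace of
$\sigma$ on $H^*(\M_G)$ \cite[Proposition 1]{FV}. Thus the character formula of
Felder and Veselov, and their formula for the Betti numbers of $\Sigma_G$,
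follow without any case by case check.

\section*{Involutions and the cohomology ring.}

Let $G$ again be arbitrary. By a {\it flat} we mean an intersection $X$ of
mirrors which meets $U$, the space $V$ included. Its pointwise stabiliser $G_X$
is a finite reflection group with fixed space $X$. For example, $V^+(\sigma)$
is a flat.

Let $\Lambda_X$ be the space of functions on the set of chambers of $G_X$ with
values in the real orientation line of $V/X$. We place it in degree
$\operatorname{codim}X$. Suppose that $X$ and $X'$ are transversal and
$X\cap X'$ is a flat. Multiplying the functions and the orientations gives a
product
$$\Lambda_X\otimes\Lambda_{X'}\to\Lambda_{X\cap X'} .$$
In all other cases we set the product equal to zero. Together with the
restriction and multiplication of differential forms, this makes
$$\mathcal F_G=\Bigl(\prod_X\Omega^*(X\cap U)\otimes\Lambda_X\Bigr)^G$$
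a graded commutative differential algebra. Let
$\mathcal E_G\subset\mathcal F_G$ consist of the families which vanish on all
flats not of the form $V^+(\sigma)$.

The $G_X$-invariants of $\Lambda_X$ form a line. For $X=V^+(\sigma)$ we denote
this line by $L_\sigma$. The group $G_1\times G_2$ acts on it trivially, and
$\Gamma_\sigma$ acts by the sign of the permutation of the simple roots of
$G_1$.

\begin{theorem}\label{T2}
For every Coxeter group $G$ of finite rank $\mathcal E_G$ is a subalgebra of
$\mathcal F_G$, and $H^*(\mathcal E_G)\cong H^*(\Sigma_G,\R)$ as rings. In
particular,
$$H^k(\Sigma_G,\R)\cong\bigoplus_{\sigma\in I_G}
H^{k-r(\sigma)}(C(\sigma),L_\sigma),$$
and $r(\sigma)$ defines a second grading of the cohomology ring.
\end{theorem}

{\bf Proof.} For a group $H$ of the form $G_X$ put
$E(H)=(\bigoplus_{\sigma}L_\sigma)^H$, the sum being over the involutions of
$H$. By Propositions \ref{gamma}(ii) and \ref{special}, the centraliser of
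$\sigma$ in $H$ acts trivially on $L_\sigma$ exactly when $\sigma$ is special
in $H$. So $E(H)$ has a basis indexed by the special classes of $H$.

{\it Step 1: $\mathcal E_G$ is a subalgebra.} Let $a,b\in\mathcal E_G$, and let
$Z$ be a flat which is not the fixed space of an involution. Then
$G_Z=H'\times H''$, where $H'$ is an irreducible factor not containing $-1$ on
the span of its roots. The component of $ab$ at $Z$ is computed from the
restrictions to $Z$ of the components of $a$ and $b$ at the flats containing
$Z$. By $G_Z$-invariance these restrictions form two elements of
$$\Omega^*(Z\cap U)\otimes E(G_Z)=\Omega^*(Z\cap U)\otimes E(H')\otimes E(H'').$$
The group $H'$ is of type $A_m$ $(m\ge2)$, $D_{2m+1}$, $E_6$ or $I_2(2m+1)$.
Its only special classes are those of the identity and of a reflection
(\cite{FV}, or the Appendix). So $E(H')$ is spanned by $1$ and an element of
degree $1$, whose square is zero by graded commutativity. A component at $Z$
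must have degree $\operatorname{rank}H'\ge2$ in this factor. Hence it vanishes.

{\it Step 2: a ring homomorphism.} For a flat $X$ let
$Y_X=\{x+iy\in\M_G:x\in X\}$. These closed submanifolds form a locally finite
family, and the normal space of $Y_X$ is $V/X$. On $Y_X$ the vector $y$ lies in
a chamber of $G_X$. So an element of $\Omega^*(X\cap U)\otimes\Lambda_X$
defines a form on $Y_X$ twisted by the normal orientation, and hence a current
on $\M_G$. Summing over $X$ we get a chain map $\gamma$ from $\mathcal F_G$ to
the currents on $\Sigma_G$. In cohomology it is given by the direct image $f_!$
under the proper immersion
$$f:Y=\Bigl(\coprod_XY_X\Bigr)/G\to\Sigma_G .$$

The submanifolds $Y_X$ and $Y_{X'}$ intersect cleanly, with excess space
$V/(X+X')$. The excess intersection formula (cf.\ \cite[\S3]{Quillen}) says
that $f_!a\cup f_!b$ is the direct image, from $Y\times_{\Sigma_G}Y$, of the
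product of $a$, $b$ and the Euler class of the excess bundle. This bundle is
flat with finite holonomy, because the stabiliser of $X$ permutes the finitely
many roots of $G_X$. Its real Euler class is therefore zero unless its rank is
zero. So only the transversal pairs contribute, and they give $\gamma(ab)$.
Thus $\gamma$ induces a ring homomorphism in cohomology.

{\it Step 3: $\gamma$ is a quasi-isomorphism on $\mathcal E_G$.} We can replace
$U$ by any invariant open subset in the definitions above. Then $\gamma$
becomes a map of bounded complexes of fine sheaves on $U/G$, and it is enough
to check the stalks. By the Poincar\'e lemma, at the orbit of $x$ we get the
map
$$E(H)\to H^*(\M_H,\R)^H,\qquad H=G_x,$$
where $\M_H$ is the complement to the mirrors of $H$ in $V\otimes\mathbb C$.

By Brieskorn's lemma \cite{Brieskorn}, $H^*(\M_H,\R)$ is the direct sum of the
spaces $A_X=H^{\operatorname{codim}X}(\M_{G_X},\R)$ over the flats $X$ through
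$x$. The line $L_\sigma$ is mapped to the $G_X$-invariants of $A_X$ for
$X=V^+(\sigma)$. For any $X$ these invariants are
$H^{\operatorname{codim}X}(\M_{G_X}/G_X,\R)$. By Corollary \ref{C2} this space
is a line if $X$ is the fixed space of an involution, and is zero otherwise.

It remains to see that $L_\sigma$ maps onto this line. The manifold
$\M_{G_X}/G_X$ is a union of open cells, one for each face of a chamber of
$G_X$: the real part lies in the face, and the imaginary part lies in a chamber
of the stabiliser of the face. Only one cell has the largest codimension
$\operatorname{codim}X$, namely the one with real part in $X$. By Poincar\'e
duality its class spans the cohomology in this degree, and this class comes
from $L_\sigma$.

Finally, $C(\sigma)$ acts properly on the convex set $U^\sigma$, so the
invariant forms with values in $L_\sigma$ compute $H^*(C(\sigma),L_\sigma)$.
Codimensions add under the product, which gives the second grading. \qed

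\medskip

For example, take the dihedral group $I_2(2k)$. Let $a$ and $b$ be the classes
given by the two kinds of reflections, and let $u$ be the class given by $-1$,
each with unit values on the chambers. The positive roots of the two kinds
alternate. Counting pairs of them with their orientations gives
$$ab=\pm\Bigl(\binom{k+1}2-\binom k2\Bigr)u=\pm ku,$$
as the relation $(st)^k=(ts)^k$ requires.

For finite $G$, Theorem \ref{T2} gives a basis of the cohomology indexed by the
special classes, together with its multiplication table. A basis with this
index set, written in logarithmic forms, was conjectured in \cite{FV} and
established by Douglass, Pfeiffer and R\"ohrle \cite{DPR}.

\section*{Concluding remarks.}

Theorem \ref{T1} reduces every generalised cohomology theory of $\Sigma_G$,
with its stable operations, to the real locus and the bundles $\xi_\sigma$. For
finite $G$ the outcome is that the exceptional Artin groups are stably built
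from the same spaces $T_k$ as the classical braid groups.

The splitting carries no information about products, and Theorem \ref{T2} uses
real coefficients in an essential way, since the Euler classes discarded in its
proof are only known to be torsion. The integral cohomology ring of a general
$\Sigma_G$ remains to be found. We also do not know whether $\mathcal E_G$ is a
model of the real homotopy type of $\Sigma_G$.

Propositions \ref{neg}(i) and \ref{first}(i) remain true when
$V\otimes\mathbb C$ is replaced by $V\otimes\R^N$ for a finite group $G$. The
second half of the argument needs $N=2$, because a reflection must act as a
reflection on the imaginary part. It would be interesting to know what replaces
(\ref{main}) for $N>2$, and for complex reflection groups.

\section*{Appendix: the partitions for finite Coxeter groups.}

In the classical types let $\sigma$ have $k$ transposed pairs of coordinates,
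$l$ reversed coordinates and $m$ fixed ones, so that $n=2k+l+m$. Its
centraliser in the group of type $B_n$ is
$(\Z_2^2\wr S_k)\times B_l\times B_m$. Dividing by $G_1\times G_2$ leaves
$S_k$. In type $D_n$ an extra factor $S_2$ appears when both $l$ and $m$ are
positive. In the exceptional types the order
$|\Gamma_\sigma|=|C(\sigma)|/(|G_1||G_2|)$ is $1$, $2$, $6$ or $24$ (see
\cite{Serre}), and by Proposition \ref{gamma} it determines the partition.

The table has one entry for each class of involutions. Zero parts are to be
omitted.

\begin{center}
\begin{tabular}{|l|l|}
\hline
$G$ & $\lambda(\sigma)$\\
\hline
$A_{n-1}$ & $(k)$, \ $2k\le n$\\
\hline
$B_n$ & $(k,1^l)$, \ $2k+l\le n$\\
\hline
$D_n$ & for even $l$: $(k,2,1^{l-2})$ if $lm>0$, and $(k,1^l)$ if $lm=0$;\\
      & the entry with $l=m=0$ is taken twice\\
\hline
$E_6$ & $\emptyset,\ (1),\ (2),\ (3),\ (3,1)$\\
\hline
$E_7$ & $\emptyset,\ (1),\ (2),\ (3),\ (3),\ (3,1),\ (3,1),\ (2,1^3),\ (1^6),\ (1^7)$\\
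\hline
$E_8$ & $\emptyset,\ (1),\ (2),\ (3),\ (4),\ (3,1),\ (3,1^2),\ (2,1^4),\ (1^7),\ (1^8)$\\
\hline
$F_4$ & $\emptyset,\ (1),\ (1),\ (1^2),\ (1^2),\ (1^3),\ (1^3),\ (1^4)$\\
\hline
$H_3$ & $\emptyset,\ (1),\ (1^2),\ (1^3)$\\
\hline
$H_4$ & $\emptyset,\ (1),\ (2),\ (1^3),\ (1^4)$\\
\hline
$I_2(2k+1)$ & $\emptyset,\ (1)$\\
\hline
$I_2(2k)$ & $\emptyset,\ (1),\ (1),\ (1^2)$\\
\hline
\end{tabular}
\end{center}

\medskip

The reduced integral homology of $T_2$ is $\Z_2$ in degree $2$. That of $T_3$
is $\Z_2$ in degree $3$ and $\Z_3$ in degree $4$. So for $E_6$ the table gives
the homology groups $\Z,\Z,\Z_2,\Z_2,\Z_6,\Z_3$ in degrees $0,\dots,5$, in
agreement with \cite{Salvetti}.

\begin{thebibliography}{99}

\bibitem{Arnold} V.I. Arnol'd, {\it On some topological invariants of algebraic
functions.} Trudy Moskov. Mat. Obshch. {\bf 21} (1970), 27--46.

\bibitem{Atiyah} M.F. Atiyah, {\it Thom complexes.} Proc. London Math. Soc.
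{\bf 11} (1961), 291--310.

\bibitem{Bourbaki} N. Bourbaki, {\it Groupes et alg\`ebres de Lie}, Ch. IV--VI.
Hermann, 1968.

\bibitem{Brieskorn} E. Brieskorn, {\it Sur les groupes de tresses.} Lecture
Notes in Math. {\bf 317} (1973), 21--44.

\bibitem{BP} E.H. Brown, F.P. Peterson, {\it On the stable decomposition of
$\Omega^2S^{r+2}$.} Trans. Amer. Math. Soc. {\bf 243} (1978), 287--298.

\bibitem{Brumfiel} G.W. Brumfiel, {\it Quotient spaces for semialgebraic
equivalence relations.} Math. Z. {\bf 195} (1987), 69--78.

\bibitem{CD} R. Charney, M.W. Davis, {\it The $K(\pi,1)$-problem for hyperplane
complements associated to infinite reflection groups.} J. Amer. Math. Soc.
{\bf 8} (1995), 597--627.

\bibitem{CCMM} F.R. Cohen, R.L. Cohen, B.M. Mann, R.J. Milgram, {\it The
topology of rational functions and divisors of surfaces.} Acta Math. {\bf 166}
(1991), 163--221.

\bibitem{CLM} F.R. Cohen, T.J. Lada, J.P. May, {\it The homology of iterated
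loop spaces.} Lecture Notes in Math. {\bf 533} (1976), Part III.

\bibitem{Davis} M.W. Davis, {\it The geometry and topology of Coxeter groups.}
Princeton Univ. Press, 2008.

\bibitem{Deligne} P. Deligne, {\it Les immeubles des groupes de tresses
g\'en\'eralis\'es.} Invent. Math. {\bf 17} (1972), 273--302.

\bibitem{DPR} J.M. Douglass, G. Pfeiffer, G. R\"ohrle, {\it On the invariants
of the cohomology of complements of Coxeter arrangements.} J. Algebra {\bf 558}
(2020).

\bibitem{ELM} M. Escart\'{\i}n Ferrer, G. Leoni, C. Mart\'{\i}nez P\'erez,
{\it Cohomology rings and $p$-local behavior of even Artin groups.}
arXiv:2606.30558.

\bibitem{FV} G. Felder, A.P. Veselov, {\it Coxeter group actions on the
complement of hyperplanes and special involutions.} J. Eur. Math. Soc. {\bf 7}
(2005), 101--116.

\bibitem{Fuks} D.B. Fuks, {\it Cohomology of the braid group mod $2$.} Funct.
Anal. Appl. {\bf 4} (1970).

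\bibitem{Goryunov} V.V. Goryunov, {\it Cohomology of braid groups of series $C$
and $D$ and certain stratifications.} Funct. Anal. Appl. {\bf 12} (1978).

\bibitem{Kozlov} D.N. Kozlov, {\it Collapsibility of $\Delta(\Pi_n)/S_n$ and
some related CW complexes.} Proc. Amer. Math. Soc. {\bf 128} (2000),
2253--2259.

\bibitem{Landi} C. Landi, {\it Cohomology rings of Artin groups.} Rend. Lincei
Mat. Appl. {\bf 11} (2000).

\bibitem{Lek} H. van der Lek, {\it The homotopy type of complex hyperplane
complements.} Thesis, Nijmegen, 1983.

\bibitem{Loo} E. Looijenga, {\it The discriminant of a real simple
singularity.} Compositio Math. {\bf 37} (1978), 51--62.

\bibitem{PS} G. Paolini, M. Salvetti, {\it Proof of the $K(\pi,1)$ conjecture
for affine Artin groups.} Invent. Math. {\bf 224} (2021), 487--572.

\bibitem{Quillen} D. Quillen, {\it Elementary proofs of some results of
cobordism theory using Steenrod operations.} Adv. Math. {\bf 7} (1971), 29--56.

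\bibitem{Salvetti} M. Salvetti, {\it The homotopy type of Artin groups.} Math.
Res. Lett. {\bf 1} (1994), 565--577.

\bibitem{Serre} J.-P. Serre, {\it Groupes de Coxeter finis: centralisateurs
d'involutions.} Preprint, arXiv.

\bibitem{Shiota} M. Shiota, {\it Nash manifolds.} Lecture Notes in Math.
{\bf 1269} (1987).

\bibitem{Snaith} V.P. Snaith, {\it A stable decomposition of $\Omega^nS^nX$.}
J. London Math. Soc. {\bf 7} (1974), 577--583.

\bibitem{Steinberg} R. Steinberg, {\it Endomorphisms of linear algebraic
groups.} Mem. Amer. Math. Soc. {\bf 80} (1968).

\bibitem{Symonds} P. Symonds, {\it The orbit space of the $p$-subgroup complex
is contractible.} Comment. Math. Helv. {\bf 73} (1998), 400--405.

\bibitem{Vain} F.V. Vainshtein, {\it Cohomology of the braid groups.} Funct.
Anal. Appl. {\bf 12} (1978).

\bibitem{Vass} V.A. Vassiliev, {\it Complements of discriminants of smooth
maps: topology and applications.} Amer. Math. Soc., 1992.

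\bibitem{Wegener} P. Wegener, {\it Prefixes of Coxeter elements are Coxeter
elements of the reflection subgroups they generate.} arXiv:2610.19755.

\bibitem{Weinstein} F.V. Weinstein, {\it Integral cohomology of classical Artin
groups: spherical types $A,C,D$ and affine types
$\widetilde B,\widetilde C,\widetilde D$.} arXiv:2609.15419.

\end{thebibliography}

\end{document}
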